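\documentclass[11pt,reqno]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\usepackage[margin=3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\de}{\partial}
\newcommand{\db}{\bar\partial}
\newcommand{\s}{\sigma}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Classification for a general Toda system]{Symmetry and classification for a general $SU(3)$ Toda system with competitive coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify all solutions of
$$
-\Delta u=2e^u+\mu e^v,\qquad -\Delta v=2e^v+\mu e^u\quad\hbox{in }\R^2,\qquad e^u,e^v\in L^1(\R^2)
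$$
for $-1<\mu<0$, the whole interval between the Toda system and the decoupled one. Every solution is radial about some point, nondegenerate, and determined by its masses up to translations and dilations. The possible masses are found explicitly. Symmetry, uniqueness and nondegeneracy all fail at both ends of the interval. We also show that no nonradial solution of the Toda system survives a perturbation of $\mu$, which answers a question of Gladiali, Grossi and Wei, and we prove the uniqueness of radial solutions with singular sources conjectured by Poliakovsky and Tarantello. The main tool is a closed scalar equation satisfied by a second order expression in the solutions of the linearized system.
\end{abstract}

\maketitle

\section{Introduction and statement of main results}

This paper concerns the classical solutions of the system
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
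-\Delta u=2e^u+\mu e^v & \hbox{ in }\R^2\\
-\Delta v=2e^v+\mu e^u & \hbox{ in }\R^2\\
\s_1:=\frac1{2\pi}\int_{\R^2}e^u<+\infty,\quad \s_2:=\frac1{2\pi}\int_{\R^2}e^v<+\infty,
\end{array}\right.
\end{equation}
where $\mu>-2$. We call $\s_1,\s_2$ the \emph{masses} of the solution. The system arises as a limit problem for non-topological vortices in Gudnason's Chern--Simons model, see \cite{GGW,PT}. It is invariant under translations and under the dilations
$$
(u,v)\mapsto\big(u(\lambda x)+2\log\lambda,\ v(\lambda x)+2\log\lambda\big),\qquad\lambda>0.
$$
By the theorem of Chen and Li \cite{CL} on the Liouville equation, the solutions with $u=v$ are given by
\begin{equation}\label{bubble}
U_{\mu,\delta,y}(x)=\log\frac{64\delta}{(2+\mu)(8\delta+|x-y|^2)^2},\qquad\delta>0,\ y\in\R^2.
\end{equation}
The basic problem is to find all the other solutions.

The \emph{cooperative} case $\mu>0$ is well understood. Radial symmetry for cooperative Liouville systems is due to Chanillo and Kiessling \cite{CK} and to Chipot, Shafrir and Wolansky \cite{CSW}. Uniqueness for given masses and nondegeneracy are due to Lin and Zhang \cite{LZ1,LZ2,LZ3}. For recent progress with singular sources see \cite{CLZ}. All these works assume that the coupling matrix has nonnegative entries.

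In the \emph{competitive} case $\mu<0$ the usual moving plane and isoperimetric arguments break down. To our knowledge the solutions have been classified only for $\mu=-1$, where \eqref{sys} is the integrable $SU(3)$ Toda system.

\medskip
\noindent{\bf Theorem} (Jost and Wang \cite{JW}). {\em For $\mu=-1$ the solutions of \eqref{sys} form an explicit family with eight real parameters. All of them have $\s_1=\s_2=4$, and the generic one is not radial about any point.}
\medskip

Gladiali, Grossi and Wei \cite{GGW} studied the other negative values of $\mu$. They found that \eqref{bubble} has more degeneracy than is due to the invariances exactly at $\mu_n=2\frac{2-n-n^2}{2+n+n^2}$, and that radial solutions bifurcate from these values for $n\ge1$. Here $\mu_1=0$ and $\mu_2=-1$. They also continued the radial Toda solutions to $\mu$ near $-1$, and asked whether the nonradial ones can be continued too \cite[Remark 1.6]{GGW}. Battaglia, Gladiali and Grossi \cite{BGG} obtained nonradial branches issuing from the values $\mu_n$. Poliakovsky and Tarantello \cite{PT} gave necessary and sufficient conditions on the masses for \emph{radial} solvability in the presence of a singular source.

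Our aim is to solve the classification problem on the whole interval $(\mu_2,\mu_1)=(-1,0)$. The main result is the following.

\begin{theorem}\label{Tsym}
Let $-1<\mu<0$ and let $(u,v)$ be any solution of \eqref{sys}. Then $u$ and $v$ are radially symmetric about a common point. If $\s_1=\s_2$, then $u=v=U_{\mu,\delta,y}$ for some $\delta$ and $y$.
\end{theorem}

The set of solutions can then be described completely.

\begin{theorem}\label{Tclass}
Let $-1<\mu<0$.
\begin{itemize}
\item[i)] Two positive numbers $\s_1,\s_2$ are the masses of a solution of \eqref{sys} if and only if
\begin{equation}\label{range}
\s_1^2+\mu\s_1\s_2+\s_2^2=2(\s_1+\s_2)\quad\hbox{and}\quad|\s_1-\s_2|<2\min\{|\mu|,1-\mu^2\}.
\end{equation}
\item[ii)] Two solutions with the same masses differ by a translation and a dilation.
\item[iii)] At every solution $(u,v)$, the space of bounded solutions of the linearized system is spanned by
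$$
(\de_{x_1}u,\de_{x_1}v),\qquad(\de_{x_2}u,\de_{x_2}v),\qquad(x\cdot\nabla u+2,\ x\cdot\nabla v+2).
$$
\end{itemize}
\end{theorem}

\begin{remark}
The interval cannot be enlarged. Symmetry, uniqueness and nondegeneracy fail for $\mu=0$, where each component can be translated and dilated on its own. They fail for $\mu=-1$ by the theorem of Jost and Wang.
\end{remark}

The next result answers the question in \cite{GGW} in the negative. It holds on both sides of $\mu=-1$.

\begin{theorem}\label{Tpert}
Let $(u,v)$ solve \eqref{sys} with $\mu=-1$. Then $(u,v)$ is a locally uniform limit of solutions of \eqref{sys} with parameters $\mu^k\to-1$, $\mu^k\ne-1$, if and only if $u$ and $v$ are radial about a common point.
\end{theorem}

For radial solutions the method also allows nonsymmetric matrices and singular sources. Consider
\begin{equation}\label{sing}
\left\{\begin{array}{ll}
-\Delta u=2e^u-a e^v-4\pi N_1\delta_0 & \hbox{ in }\R^2\\
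-\Delta v=2e^v-b e^u-4\pi N_2\delta_0 & \hbox{ in }\R^2\\
e^u,e^v\in L^1(\R^2),
\end{array}\right.
\end{equation}
where $u-2N_1\log|x|$ and $v-2N_2\log|x|$ are continuous at the origin.

\begin{theorem}\label{Tsing}
Let $a,b\in(0,1]$, $(a,b)\neq(1,1)$, and $N_1,N_2>-1$. Two radial solutions of \eqref{sing} with the same masses differ by a dilation. At each radial solution, the bounded radial solutions of the linearized system are the multiples of $(x\cdot\nabla u+2,\ x\cdot\nabla v+2)$.
\end{theorem}

\begin{remark}
Poliakovsky and Tarantello \cite[Section 2]{PT} conjectured this statement for $a=b=2\tau$, $N_1=N>0$, $N_2=0$ and $\tau<(N+1+\sqrt{(N+1)^2+4})^{-1}$. Theorem \ref{Tsing} gives it for all $\tau\in(0,\frac12)$. It is false for $\tau=\frac12$, by \cite{LWY}.
\end{remark}

\begin{remark}
We do not classify the solutions for $\mu<-1$. In particular, Theorem \ref{Tpert} does not exclude nonradial solutions which lose compactness as $\mu$ increases to $-1$. We also leave open the radial symmetry for $a\ne b$.
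\end{remark}

Let us describe the idea of the proofs. With each solution of the linearized system that vanishes at infinity we associate a quadratic differential $\zeta\,dz^2$. The key observation is that $\zeta$ satisfies a closed \emph{scalar} equation,
\begin{equation}\label{keyintro}
\de_{\bar z}\big(\zeta_z-(u+v)_z\,\zeta\big)=\frac{1+\mu}2\,(e^u+e^v)\,\zeta,
\end{equation}
at every solution $(u,v)$, radial or not. For $\mu=-1$ this is a conservation law. It corresponds to the cubic holomorphic invariant of the Toda system, and such invariants and their linearizations are the basis of the nondegeneracy theorems in \cite{WZZ,LWY}. For $\mu>-1$ the conservation law is lost, but the defect has a sign. An integration by parts of Bochner--Kodaira type then gives $\zeta=0$ as soon as $e^{-u-v}|\zeta|^2$ is bounded.

When $\s_1\neq\s_2$ we apply this to the angular derivative of $(u,v)$. Deducing symmetry from the linearized operator in this way is a standard device, see for instance \cite{CLZ}. Here the center of rotation has to be chosen with care. We show that one and the same center removes the leading nonradial term of both components at infinity. The Pohozaev identity then gives exactly the bound that is needed.

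The paper is organized in five further sections. In Section \ref{s2} we derive \eqref{keyintro} and the vanishing lemma. Section \ref{s3} contains the expansions at infinity. Theorem \ref{Tsym} is proved in Section \ref{s4}, Theorems \ref{Tsing} and \ref{Tclass} in Section \ref{s5}, and Theorem \ref{Tpert} in Section \ref{s6}.

\section{The linearized operator}\label{s2}

We identify $\R^2$ with $\C$ and write $z=x_1+ix_2$, $r=|z|$, $\de=\de_z$ and $\db=\de_{\bar z}$, so that $\Delta=4\de\db$. We also write $(u_1,u_2)=(u,v)$. In this section $a,b>0$, $ab<4$,
$$
A=\begin{pmatrix}2&-a\\-b&2\end{pmatrix},
$$
and $(u,v)$ is a smooth solution of
\begin{equation}\label{gen}
-\Delta u=2e^u-ae^v,\qquad-\Delta v=2e^v-be^u
\end{equation}
in $\Omega=\C$ or in $\Omega=\C\setminus\{0\}$. System \eqref{sys} corresponds to $a=b=-\mu$. The linearized system is
\begin{equation}\label{lin}
-\Delta\xi_1=2e^u\xi_1-ae^v\xi_2,\qquad-\Delta\xi_2=2e^v\xi_2-be^u\xi_1,
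\end{equation}
and its solutions are always taken real valued. In terms of $\psi=A^{-1}\xi$ it reads
\begin{equation}\label{psi}
-\Delta\psi_j=e^{u_j}\xi_j,\qquad\xi_1=2\psi_1-a\psi_2,\qquad\xi_2=2\psi_2-b\psi_1.
\end{equation}
Define
\begin{equation}\label{zeta}
\zeta_j=\de^2\psi_j-\de u_j\,\de\psi_j=e^{u_j}\de\big(e^{-u_j}\de\psi_j\big),\qquad
\omega=e^u\de\psi_2-e^v\de\psi_1,
\end{equation}
and let $D$ be the operator $Df=\de f-\de(u+v)\,f$.

\begin{lemma}\label{Lkey}
We have
\begin{equation}\label{dbz}
4\db\zeta_1=a\omega,\qquad4\db\zeta_2=-b\omega.
\end{equation}
In particular $b\zeta_1+a\zeta_2$ is holomorphic. If it vanishes identically, then $\zeta:=\zeta_1/a=-\zeta_2/b$ satisfies
\begin{equation}\label{key}
\db D\zeta=V\zeta,\qquad V=\tfrac12\big((1-b)e^u+(1-a)e^v\big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{gen} and \eqref{psi},
\begin{align*}
4\db\zeta_1&=\de\Delta\psi_1-\de u\,\Delta\psi_1-\Delta u\,\de\psi_1\\
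&=-e^u\de(2\psi_1-a\psi_2)+(2e^u-ae^v)\de\psi_1=a\omega.
\end{align*}
Exchanging the two components gives the second formula in \eqref{dbz}.

Next, $D(e^u\de\psi_2)=e^u\zeta_2$ and $D(e^v\de\psi_1)=e^v\zeta_1$. If $b\zeta_1+a\zeta_2=0$, it follows that
$$
4D\db\zeta=D\omega=e^u\zeta_2-e^v\zeta_1=-(be^u+ae^v)\zeta.
$$
On the other hand,
$$
4(\db D-D\db)\zeta=-\Delta(u+v)\,\zeta=\big((2-b)e^u+(2-a)e^v\big)\zeta.
$$
The sum of these two identities is \eqref{key}.
\end{proof}

The function $b\zeta_1+a\zeta_2$ is, up to a constant factor, the linearization of the classical holomorphic energy--momentum tensor of \eqref{gen}. The potential $V$ is nonnegative when $a,b\le1$, and this gives the following vanishing result.

\begin{lemma}\label{Lvan}
Let $a,b\in(0,1]$. Assume that $b\zeta_1+a\zeta_2=0$ and that $e^{-u-v}|\zeta|^2$ is bounded in $\Omega$. Then $e^{-u-v}\bar\zeta$ is holomorphic. If moreover $(a,b)\ne(1,1)$, then $\zeta=0$.
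\end{lemma}

\begin{proof}
Put $\rho=e^{-u-v}$. We have $\db(\rho\bar\zeta)=\rho\,\overline{D\zeta}$, so \eqref{key} gives
$$
\db\big(\rho\,\bar\zeta\,D\zeta\big)=\rho|D\zeta|^2+V\rho|\zeta|^2.
$$
Let $\chi\in C_c^\infty(\C\setminus\{0\})$ be real. Multiplying by $\chi^2$ and integrating by parts,
$$
\int\chi^2\rho\big(|D\zeta|^2+V|\zeta|^2\big)=-2\int\chi\,\db\chi\,\rho\,\bar\zeta\,D\zeta
\le\frac12\int\chi^2\rho|D\zeta|^2+\frac12\int|\nabla\chi|^2\rho|\zeta|^2.
$$
Choose $\chi=\chi_0(L^{-1}\log r)$, with $\chi_0\in C_c^\infty(\R)$ equal to $1$ on $[-1,1]$. Then $\int|\nabla\chi|^2=O(1/L)$. Since $V\ge0$, letting $L\to\infty$ we get $D\zeta=0$ and $V\zeta=0$. Finally, $V>0$ if $(a,b)\ne(1,1)$.
\end{proof}

\begin{lemma}\label{LY}
If $\zeta_1=\zeta_2=0$, there is a holomorphic function $Y$ in $\Omega$ such that
\begin{equation}\label{Y}
Y=-4e^{-u_j}\db\psi_j\quad\hbox{and}\quad\xi_j=Y'+Y\de u_j\qquad\hbox{for }j=1,2.
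\end{equation}
\end{lemma}

\begin{proof}
By \eqref{dbz} we have $\omega=0$, that is, $e^{-u}\de\psi_1=e^{-v}\de\psi_2$. By \eqref{zeta} this function is antiholomorphic. Since $\psi$ is real, the first formula in \eqref{Y} defines a holomorphic function independent of $j$. Then $e^{u_j}\xi_j=-4\de\db\psi_j=\de(e^{u_j}Y)$.
\end{proof}

\section{The behavior at infinity}\label{s3}

In this section $(u,v)$ solves \eqref{sys} with $a=b=-\mu\in(0,2)$. We set $\s=(\s_1,\s_2)$ and $m=A\s$, that is,
$$
m_1=2\s_1-a\s_2,\qquad m_2=2\s_2-a\s_1.
$$
We write $f=O_*(r^{-\gamma})$ if $|\nabla^lf|\le C_lr^{-\gamma-l}$ for $r\ge1$ and all $l\ge0$.

We recall the multipole expansion. If $\gamma>0$ is not an integer and $f$ is real with $|f|\le(1+r)^{-2-\gamma}$, then for $r\ge1$
\begin{equation}\label{multi}
\int_{\C}\log|z-y|\,f(y)\,dy=\log r\int_\C f-\sum_{1\le l<\gamma}\frac1l\Re\Big(z^{-l}\int_\C y^lf(y)\,dy\Big)+O(r^{-\gamma}).
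\end{equation}
Here $dy$ is the Lebesgue measure, and the constant depends only on $\gamma$. To see this, use Taylor's formula for $\log(1-y/z)$ in $|y|<r/2$. In $|y|>r/2$, the function $\log|1-y/z|$ and each Taylor term contribute $O(r^{-\gamma})$ separately.

The first lemma is essentially known (compare \cite[Section 2]{PT}). We include the proof because we shall need uniform constants in Section \ref{s6}.

\begin{lemma}\label{Las}
We have $m_1,m_2>2$. For $0<\nu<\min\{1,m_1-2,m_2-2\}$ and suitable constants $K_j$,
\begin{equation}\label{asu}
u_j=-m_j\log r+K_j+O_*(r^{-\nu}).
\end{equation}
\end{lemma}

\begin{proof}
Consider first a solution of \eqref{gen} in $B_2$ with $\int_{B_2}(e^u+e^v)\le1$. Write $u_j=g_j+h_j$, with $h_j$ harmonic and $g_j=0$ on $\de B_2$. Since $\|\Delta g_j\|_{L^1}\le2$, the inequality of Brezis and Merle \cite[Theorem 1]{BM} gives $\int_{B_2}e^{2|g_j|}\le C$. From $h_j^+\le e^{u_j}+|g_j|$ and the mean value property we get $h_j\le C$ in $B_1$. So $e^u$ and $e^v$, and hence $\Delta u_j$ and $u_j^+$, are bounded in $L^2(B_1)$. Therefore $u_j(0)\le C$.

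We apply this, after rescaling, in the discs $B_{r/2}(z)$ with $r$ large, and obtain $e^{u_j}\le C(1+r)^{-2}$. Let
$$
w_j(z)=\frac1{2\pi}\int_\C\log\frac{1+|y|}{|z-y|}\,e^{u_j(y)}\,dy.
$$
Splitting the integral at $|y-z|=r/2$, we find $|\nabla w_j|\le C/(1+r)$. The function $u_j-(Aw)_j$ is harmonic and bounded above by $C\log(2+r)$, so it is constant. Thus $|\nabla u_j|\le C/(1+r)$. If $\tilde u_j(r)$ denotes the mean of $u_j$ on $\de B_r$, we get
\begin{equation}\label{mean}
u_j=\tilde u_j+O(1),\qquad r\tilde u_j'=-(As(r))_j,\qquad s_j(r):=\frac1{2\pi}\int_{B_r}e^{u_j}.
\end{equation}
Hence $u_j=-(m_j+o(1))\log r$, and integrability gives $m_j\ge2$.

Suppose that $m_1=m_2=2$. Then $r(\tilde u_1+\tilde u_2)'=-(2-a)(s_1+s_2)\ge-4$, so $e^{(u+v)/2}$ is not integrable, which is false. Suppose next that $m_1=2<m_2$. Then $\s_2-s_2(r)=O(r^{-\varepsilon})$ for some $\varepsilon>0$, and
$$
r\tilde u_1'+2=2(\s_1-s_1)-a(\s_2-s_2)\ge-Cr^{-\varepsilon}.
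$$
So $u+2\log r$ is bounded below at infinity, which is again false. The case $m_2=2<m_1$ is the same, and thus $m_1,m_2>2$.

Now $e^{u_j}=O(r^{-2-\nu})$, and \eqref{multi} gives \eqref{asu} with remainder $O(r^{-\nu})$. The bounds on the derivatives follow from interior elliptic estimates on rescaled annuli.
\end{proof}

\begin{lemma}\label{Llin}
Every bounded solution $\xi$ of \eqref{lin} in $\C$ has a limit at infinity. If this limit is zero, there is $c=(c_1,c_2)\in\C^2$ such that
\begin{equation}\label{exp1}
\psi_j=\Re(c_jz^{-1})+O_*(r^{-1-\nu}),\qquad\zeta_j=\frac{4-m_j}4\,c_jz^{-3}+O_*(r^{-3-\nu}).
\end{equation}
If in addition $c=0$, there is $d\in\C^2$ such that
\begin{equation}\label{exp2}
\psi_j=\Re(d_jz^{-2})+O_*(r^{-2-\nu}),\qquad\zeta_j=\frac{6-m_j}2\,d_jz^{-4}+O_*(r^{-4-\nu}).
\end{equation}
The numbers $|c|$, $|d|$ and all the constants are controlled by $\nu$, $\|A^{-1}\|$, $\|\xi\|_\infty$, $\max_{j}\sup_{B_1}u_j$ and the constants in \eqref{asu}.
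\end{lemma}

\begin{proof}
By \eqref{psi} and Liouville's theorem, $\psi_j$ differs by a constant from
$$
-\frac1{2\pi}\int_\C\log|z-y|\,e^{u_j(y)}\xi_j(y)\,dy.
$$
Since $\psi_j$ is bounded, \eqref{multi} shows that $\int e^{u_j}\xi_j=0$ and that $\psi=\psi(\infty)+O(r^{-\nu})$.

Let $\psi(\infty)=0$. Whenever $\psi=O(r^{-\beta})$, we may use \eqref{multi} with any noninteger $\gamma\le\beta+\nu$. After finitely many steps we get $\psi=O(r^{-1})$, and then the expansion of $\psi_j$ in \eqref{exp1}. If $c=0$, the iteration continues up to $\psi=O(r^{-2})$ and gives the expansion in \eqref{exp2}. Derivatives are estimated by rescaling. The formulas for $\zeta_j$ follow from \eqref{zeta} and $\de u_j=-m_j/(2z)+O_*(r^{-1-\nu})$.
\end{proof}

We call $c$ the \emph{dipole} of $\xi$. For $p\in\C$ let $T_p=(p\cdot\nabla u,\ p\cdot\nabla v)$ be the derivative of $(u,v)$ in the direction $p$. It solves \eqref{lin}. Since $p\cdot\nabla\log r=\Re(p/z)$ and $A^{-1}m=\s$, we see from \eqref{asu} that
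\begin{equation}\label{dip}
T_p\hbox{ vanishes at infinity and has dipole }-p\s.
\end{equation}

\begin{lemma}\label{Lpoh}
Let $\xi$ be a solution of \eqref{lin} in $\C$ which vanishes at infinity. Then $\zeta_1+\zeta_2=0$, so that $\zeta$ is defined and satisfies \eqref{key}. The dipole of $\xi$ satisfies
\begin{equation}\label{constr}
(4-m_1)c_1+(4-m_2)c_2=0.
\end{equation}
In particular we have the Pohozaev identity
\begin{equation}\label{poh}
(4-m_1)\s_1+(4-m_2)\s_2=0,
\end{equation}
which can also be written as
\begin{equation}\label{eight}
m_1+m_2=(2-a)(\s_1+\s_2)=8-(2+a)\frac{(\s_1-\s_2)^2}{\s_1+\s_2}\le8.
\end{equation}
\end{lemma}

\begin{proof}
The function $\zeta_1+\zeta_2$ is entire by Lemma \ref{Lkey} and tends to zero by \eqref{exp1}, so it vanishes. Its term of order $z^{-3}$ gives \eqref{constr}. Taking $\xi=T_1$ we get \eqref{poh}. Finally, \eqref{eight} follows from
$$
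2(m_1\s_1+m_2\s_2)=(2-a)(\s_1+\s_2)^2+(2+a)(\s_1-\s_2)^2.\qedhere
$$
\end{proof}

\section{A symmetry result: proof of Theorem \ref{Tsym}}\label{s4}

We keep the setting of Section \ref{s3}. The next two lemmas hold for all $a\in(0,2)$ and will be used again in Section \ref{s6}.

\begin{lemma}\label{Ldip}
Let $\xi$ be a solution of \eqref{lin} in $\C$ which vanishes at infinity.
\begin{itemize}
\item[i)] If $\s_1\ne\s_2$, there is $p\in\C$ such that $\xi-T_p$ has zero dipole.
\item[ii)] If $\xi$ has zero dipole and $\zeta=0$, then $\xi=0$.
\end{itemize}
\end{lemma}

\begin{proof}
i) We have $m_1-m_2=(2+a)(\s_1-\s_2)\ne0$. So the solutions of \eqref{constr} form a complex line in $\C^2$. By \eqref{poh} this line is $\C\s$, and the claim follows from \eqref{dip}.

ii) Let $Y$ be given by Lemma \ref{LY}. By \eqref{Y}, \eqref{asu} and \eqref{exp2}, $Y$ is entire and $Y=O(r^{m_1-3})$. Suppose that $Y\not\equiv0$. Then $Y$ is a polynomial with leading term $\alpha z^l$, where $\alpha\ne0$ and $0\le l\le m_1-3$, and
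$$
\xi_j=\alpha\Big(l-\frac{m_j}2\Big)z^{l-1}+o(r^{l-1}).
$$
Since $\xi=O(r^{-2})$, we must have $m_1=m_2=2l$. Then $l\le2l-3$, so $m_1+m_2=4l\ge12$. This contradicts \eqref{eight}. Hence $Y=0$ and $\xi=0$.
\end{proof}

\begin{lemma}\label{Leq}
Assume that $\s_1=\s_2$, so that $m_1=m_2=4$ by \eqref{eight}.
\begin{itemize}
\item[i)] For every solution $\xi$ of \eqref{lin} in $\C$ which vanishes at infinity, $\zeta=\kappa z^{-4}+O_*(r^{-5})$ for some $\kappa\in\C$.
\item[ii)] If $\zeta=0$ both for $\xi=T_1$ and for $\xi=T_i$, then $u=v=U_{\mu,\delta,y}$ for some $\delta,y$.
\end{itemize}
\end{lemma}

\begin{proof}
i) The functions $\hat u_j(w)=u_j(1/w)-4\log|w|$ and $\hat\xi(w)=\xi(1/w)$ solve \eqref{gen} and \eqref{lin} for $w\ne0$. They are bounded near $w=0$, so they extend smoothly across this point. Let $\hat\zeta_j$ be the corresponding functions \eqref{zeta}. The chain rule gives $\zeta_j(z)=z^{-4}\hat\zeta_j(1/z)$, and the claim follows.

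ii) Let $h=u-v$. Subtracting the two components in \eqref{Y}, we find entire functions $Y_1,Y_2$ with $\de_{x_1}h=Y_1\de h$ and $\de_{x_2}h=Y_2\de h$. Therefore
$$
\db h=Y\de h,\qquad Y=\tfrac12(Y_1+iY_2).
$$
Suppose that $h$ is not constant. As $h$ is real, $|\db h|=|\de h|$, and so $|Y|=1$ on a nonempty open set. Then $Y\equiv e^{2i\theta}$ for a real constant $\theta$, and $\Im(e^{i\theta}\de h)=0$. Thus $h$ is constant on each line of direction $ie^{i\theta}$. But $h$ has a finite limit at infinity by \eqref{asu}, so $h$ is constant, a contradiction.

Hence $0=-\Delta h=(2+a)(e^u-e^v)$. So $u=v$, and \eqref{bubble} applies.
\end{proof}

\begin{proposition}\label{Pker}
Let $0<a<1$ and $\s_1\ne\s_2$. Then every solution of \eqref{lin} in $\C$ which vanishes at infinity equals $T_p$ for some $p\in\C$.
\end{proposition}

\begin{proof}
By Lemma \ref{Ldip} i) we may subtract some $T_p$ and assume that the dipole is zero. Then $\zeta=O(r^{-4})$ by \eqref{exp2}. Using \eqref{asu} and \eqref{eight},
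$$
e^{-u-v}|\zeta|^2=O(r^{m_1+m_2-8})=O(1)\qquad\hbox{as }r\to\infty.
$$
Lemma \ref{Lvan} gives $\zeta=0$, and Lemma \ref{Ldip} ii) gives $\xi=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tsym}]
Let $\s_1\ne\s_2$. The angular derivative $\big((iz)\cdot\nabla u,\ (iz)\cdot\nabla v\big)$ solves \eqref{lin} and vanishes at infinity by \eqref{asu}. By Proposition \ref{Pker} it equals some $T_p$. With $z_0=-ip$ this means
$$
\big(i(z-z_0)\big)\cdot\nabla u=\big(i(z-z_0)\big)\cdot\nabla v=0.
$$
So $u$ and $v$ are radial about $z_0$.

Let $\s_1=\s_2$. For $\xi=T_1$ and $\xi=T_i$, Lemma \ref{Leq} i) shows that $e^{-u-v}|\zeta|^2$ is bounded. Hence $\zeta=0$ in both cases by Lemma \ref{Lvan}, and we conclude by Lemma \ref{Leq} ii).
\end{proof}

\section{A uniqueness result: proof of Theorems \ref{Tsing} and \ref{Tclass}}\label{s5}

We now consider radial solutions of \eqref{sing}. As Lin and Zhang \cite{LZ1,LZ3} did in the cooperative case, we deduce uniqueness from nondegeneracy by studying the masses as functions of the initial values. Here nondegeneracy comes from Lemma \ref{Lvan}.

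For the moment let $a,b>0$ and $ab<4$. Set $n_j=2+2N_j>0$, $t=\log r$, $E_j=r^2e^{u_j}$ and $s_j=\frac1{2\pi}\int_{B_r}e^{u_j}$. A dot denotes the derivative in $t$, and inequalities between vectors are meant componentwise. The equations become
\begin{equation}\label{ode}
\dot s_j=E_j,\qquad\dot E_j=\big(n_j-(As)_j\big)E_j,\qquad(s,E)\to0\ \hbox{ as }t\to-\infty.
\end{equation}
If $\alpha_j$ is the value of $u_j-2N_j\log r$ at the origin, they are equivalent to
$$
\log E_j(t)=n_jt+\alpha_j-\int_{-\infty}^t(t-t')\,(AE)_j(t')\,dt'.
$$
By the contraction principle, for every $\alpha\in\R^2$ this equation has a unique solution near $t=-\infty$, which depends smoothly on $\alpha$, $a$ and $b$. Differentiating in $t$ one checks that
\begin{equation}\label{first}
bE_1+aE_2=P(s):=bn_1s_1+an_2s_2-bs_1^2-as_2^2+ab\,s_1s_2.
\end{equation}
The quadratic polynomial $P$ is strictly concave, and
\begin{equation}\label{gradP}
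\nabla P(s)=\big(b(n_1-(As)_1),\ a(n_2-(As)_2)\big).
\end{equation}

\begin{lemma}\label{Lode}
\begin{itemize}
\item[i)] For every $\alpha$ the solution is global and has finite masses $\s=s(+\infty)$. They satisfy $P(\s)=0$ and $m_j:=(A\s)_j>n_j$ for $j=1,2$. Moreover $E_j$ is comparable to $e^{n_jt}$ as $t\to-\infty$ and to $e^{-(m_j-n_j)t}$ as $t\to+\infty$.
\item[ii)] Let $P(p)=0$ and $Ap\ge n$. For every $\varepsilon>0$ there is $\eta>0$ such that any solution with $|s(t_0)-p|<\eta$ satisfies $|s(t)-p|<\varepsilon$ for all $t\ge t_0$.
\end{itemize}
\end{lemma}

\begin{proof}
i) By \eqref{first}, $s$ stays in the compact set $\{P\ge0\}$ and $E$ is bounded. So the solution is global and $s$ increases to a limit $\s$. Since $E$ is integrable, we have $P(\s)=0$, $E\to0$ and $m\ge n$.

If $m=n$, then $\s$ is the maximum point of $P$, which is impossible because $P(s(t))>0$. If $m_1=n_1$ and $m_2>n_2$, then $\s_2-s_2$ decays exponentially and $\dot E_1/E_1\ge-a(\s_2-s_2)$, so $E_1$ does not tend to zero. The remaining case of equality is symmetric. Thus $m_j>n_j$. Consequently $s$ converges exponentially at both ends, and the last assertion follows from \eqref{ode}.

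ii) We have $\nabla P(p)\le0$. By strict concavity, $p$ is the only point with $s\ge p$ and $P(s)\ge0$. The claim follows by compactness, since $s(t)$ is increasing and $P(s(t))>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tsing}]
\emph{Nondegeneracy.} Let $\xi$ be a bounded radial solution of \eqref{lin} in $\C\setminus\{0\}$. Then $\ddot\psi_j=-E_j\xi_j$. Since $\psi$ is bounded, $\dot\psi_j$ tends to zero as $t\to\pm\infty$, and Lemma \ref{Lode} i) gives $\dot\psi_j=O(E_j)$ on $\R$. On radial functions $z\de=\bar z\db=\frac12\de_t$. Hence
$$
z^2\zeta_j=\tfrac14\big(\ddot\psi_j-(2+\dot u_j)\dot\psi_j\big)
$$
is real, radial, and tends to zero at both ends. The holomorphic function $z^2(b\zeta_1+a\zeta_2)$ is therefore zero.

Put $g=z^2\zeta$. By \eqref{dbz},
$$
4\dot g=E_1\dot\psi_2-E_2\dot\psi_1=O(E_1E_2).
$$
Integrating from each end we get $g=O(E_1E_2)$. Thus $e^{-u-v}|\zeta|^2=g^2/(E_1E_2)$ is bounded, and $\zeta=0$ by Lemma \ref{Lvan}. In Lemma \ref{LY}, the holomorphic function $Y/z=-2\dot\psi_1/E_1$ is real, so it is a constant $2\lambda$. Then \eqref{Y} gives $\xi_j=\lambda(ru_j'+2)$.

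\emph{Uniqueness.} A dilation adds a multiple of $(n_1,n_2)$ to $\alpha$. So we may assume that $\alpha=(0,-\ell)$ with $\ell\in\R$. Let $\s(\ell)$ be the corresponding masses. By continuous dependence and Lemma \ref{Lode} ii), applied with $p=\s(\ell_0)$, there are $C,\gamma>0$ such that $E_j\le Ce^{-\gamma|t|}$ for all $\ell$ near a given $\ell_0$. The function $\xi=\de_\ell(u,v)$ satisfies
$$
\ddot\xi=-A\begin{pmatrix}E_1\xi_1\\E_2\xi_2\end{pmatrix},\qquad\xi(-\infty)=(0,-1),\qquad\dot\xi(-\infty)=0.
$$
Gronwall's lemma gives $|\xi|\le C(1+t^+)$, locally uniformly in $\ell$. Hence $\s(\ell)$ is of class $C^1$, and $\s_j'(\ell)=\int_\R E_j\xi_j\,dt$.

Suppose that $\s'(\ell)=0$. Then $\dot\xi$ decays exponentially as $t\to+\infty$, so $\xi$ is bounded. By the first part of the proof, $\xi(-\infty)$ is a multiple of $(n_1,n_2)$, which is false. So $\s'(\ell)\ne0$. Differentiating $P(\s(\ell))=0$ and using \eqref{gradP},
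$$
b(m_1-n_1)\s_1'+a(m_2-n_2)\s_2'=0.
$$
Thus $\s_1'\s_2'<0$ for every $\ell$, and
\begin{equation}\label{mono}
\ell\mapsto\s_2(\ell)-\s_1(\ell)\hbox{ is strictly monotone on }\R.
\end{equation}
In particular the masses determine $\ell$.
\end{proof}

It remains to compute the range of the masses. As $\ell\to+\infty$ the solution splits into a tower of Liouville bubbles. This mechanism was analyzed for $N_1>0$ in \cite{PT}, and we give a direct argument for our case.

\begin{lemma}\label{Llim}
Let $a=b\in(0,1)$ and $N_1=N_2=0$. Then
$$
\lim_{\ell\to\pm\infty}\big(\s_2(\ell)-\s_1(\ell)\big)=\pm2\min\{a,1-a^2\}.
$$
\end{lemma}

\begin{proof}
Up to a dilation, exchanging $u$ and $v$ changes $\ell$ into $-\ell$. So we consider only $\ell\to+\infty$. We say that a point $p$ is \emph{reached} if its distance from the curve $s(\R)$ tends to zero as $\ell\to+\infty$. The set of such points is closed.

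As $\ell\to+\infty$, on compact sets $e^v\to0$ and $u$ converges to a radial solution of $-\Delta u=2e^u$, whose mass is $2$. Hence $(2,0)$ is reached.

Let $e_1,e_2$ be the standard basis and $\{j,l\}=\{1,2\}$. We claim that, if $p$ is reached, $P(p)=0$ and $(Ap)_j<2<(Ap)_l$, then
$$
p'=p+\big(2-(Ap)_j\big)e_j
$$
is reached and $P(p')=0$.

Fix $\eta>0$ so small that $(As)_j<2<(As)_l$ on the closed triangle $\{p+q:q\ge0,\ q_1+q_2\le\eta\}$. Choose $t_\ell$ with $s(t_\ell)\to p$. Then $E(t_\ell)\to0$ by \eqref{first}. Since $(A\s(\ell))_j>2$, for large $\ell$ there is a time $t_\ell'>t_\ell$ at which $s_1+s_2=p_1+p_2+\eta$. On $[t_\ell,t'_\ell]$ we have $\dot E_l\le-\gamma E_l$ with $\gamma>0$ independent of $\ell$. Hence $E_l(t_\ell')\to0$ and $s(t_\ell')\to p+\eta e_j$.

By \eqref{first}, $(s,E)(t'_\ell)$ converges. The trajectory of the differential equations in \eqref{ode} through the limit point has $E_l=0$ and $s=p+\theta e_j$, where
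$$
\dot\theta=a^{-1}P(p+\theta e_j)=\theta\big(2-(Ap)_j-\theta\big),\qquad\theta(0)=\eta.
$$
Along it $s$ tends to $p'$. The claim now follows from continuous dependence.

At $p=(2,0)$ we have $Ap=(4,-2a)$. So $p'=(2,2+2a)$ is reached, and
$$
Ap'=(4-2a-2a^2,\ 4+2a).
$$
If $a\le1-a^2$, then $Ap'\ge(2,2)$, and Lemma \ref{Lode} ii) gives $\s(\ell)\to p'$. If $a>1-a^2$, we apply the claim once more and reach $p''=(2a+2a^2,\ 2+2a)$. Now
$$
Ap''=\big(2a+2a^2,\ (2+2a)(2-a^2)\big)\ge(2,2),
$$
so $\s(\ell)\to p''$. The limit of $\s_2-\s_1$ is $2a$ in the first case and $2-2a^2$ in the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Tclass}]
By Theorem \ref{Tsym}, every solution is a translate of a radial one. So ii) follows from Theorem \ref{Tsing}.

The equation in \eqref{range} is \eqref{poh}. By \eqref{mono} and Lemma \ref{Llim}, the values taken by $\s_1-\s_2$ are exactly those allowed in \eqref{range}. Each such value $y$ corresponds to only one positive solution of the equation. Indeed, $S=\s_1+\s_2$ solves $(2-a)S^2-8S+(2+a)y^2=0$. Since $|y|<2$, this polynomial is nonpositive at $S=|y|$, so at most one root exceeds $|y|$. This proves i).

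For iii) we may assume that the solution is radial about the origin. Let $\s_1\ne\s_2$ and let $\xi$ be a bounded solution of \eqref{lin}. Its mean over circles is a bounded radial solution, hence a multiple of $(x\cdot\nabla u+2,\ x\cdot\nabla v+2)$ by Theorem \ref{Tsing}. The difference between $\xi$ and its mean vanishes at infinity by Lemma \ref{Llin}, so it equals some $T_p$ by Proposition \ref{Pker}. If $\s_1=\s_2$, then $u=v=U_{\mu,\delta,y}$. At these solutions, iii) holds for every $\mu>-2$ different from all the $\mu_n$, by \cite[Lemma 1.1]{GGW}.
\end{proof}

\section{Nonradial Toda solutions do not persist: proof of Theorem \ref{Tpert}}\label{s6}

Suppose first that $(u,v)$ is radial about a point. For $\mu\in(-2,0)$, take the radial solution with the same values at the center. It has finite masses by Lemma \ref{Lode} and depends continuously on $\mu$. This gives one implication, which is also contained in \cite[Theorem 1.5]{GGW}.

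For the converse we cannot use the sign of $V$. We replace it by an identity for the moments of $\zeta$.

\begin{lemma}\label{Lmom}
Let $(u,v)$ solve \eqref{sys} with $a=-\mu\in(0,2)$, and put $M=(m_1+m_2)/2$. Let $\xi$ be a solution of \eqref{lin} in $\C$ which vanishes at infinity.
\begin{itemize}
\item[i)] Suppose that $\zeta=\kappa z^{-l}+O_*(r^{-l-\nu})$ with $l\in\{3,4\}$. Then, for every polynomial $q=q_lz^l+\dots+q_0$,
\begin{equation}\label{mom}
(1-a)\int_\C(e^u+e^v)\,\zeta\,q=2\pi(M-l)\,\kappa\,q_l.
\end{equation}
\item[ii)] Suppose that $a=1$ and that $\int_\C(e^u+e^v)\zeta q=0$ for all polynomials $q(z)$ of degree at most $4$. Then $\zeta=0$.
\end{itemize}
\end{lemma}

\begin{proof}
i) By \eqref{key}, $\db(qD\zeta)=\frac{1-a}2(e^u+e^v)\zeta q$. By \eqref{asu},
$$
qD\zeta=(M-l)\kappa q_lz^{-1}+O(r^{-1-\nu}).
$$
Use $\int_{B_R}\db F=\frac1{2i}\oint_{\de B_R}F\,dz$ and let $R\to\infty$.

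ii) By the theorem of Jost and Wang, $\s_1=\s_2$. Hence $\zeta=O(r^{-4})$ by Lemma \ref{Leq} i), and $e^{-u-v}=O(r^8)$. By Lemma \ref{Lvan}, $q=e^{-u-v}\bar\zeta$ is entire. Since $q=O(r^4)$, it is a polynomial of degree at most $4$. For this $q$ the assumption reads $\int(e^u+e^v)e^{-u-v}|\zeta|^2=0$.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{Tpert}]
Let $(u^k,v^k)$ solve \eqref{sys} with $a_k=-\mu^k\to1$, $a_k\ne1$, and converge locally uniformly to $(u,v)$. By elliptic estimates the convergence holds in $C^\infty_{loc}$. All quantities attached to $(u^k,v^k)$ carry the index $k$.

We first show that the estimates of Section \ref{s3} are uniform. Fatou's lemma gives $\liminf\s_j^k\ge4$, while $\s_1^k+\s_2^k\le8/(2-a_k)$ by \eqref{eight}. Hence $\s_j^k\to4$, $m_j^k\to4$, and $e^{u_j^k}\to e^{u_j}$ in $L^1(\R^2)$. So there is $R$ such that, for large $k$,
$$
\int_{\C\setminus B_R}(e^{u^k}+e^{v^k})\le1\qquad\hbox{and}\qquad(A^ks^k(r))_j\ge\frac72\quad\hbox{for }r\ge R.
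$$
The proof of Lemma \ref{Las} now gives \eqref{mean} with uniform constants, and therefore
\begin{equation}\label{unif}
e^{u^k}+e^{v^k}\le C(1+r)^{-7/2}.
\end{equation}
It follows that Lemmas \ref{Las} and \ref{Llin} hold with $\nu=1/2$ and with constants independent of $k$. Passing to a subsequence, we are in one of two cases.

\smallskip
\emph{Case 1: $\s_1^k=\s_2^k$ for all $k$.} Let $\xi^k=T^k_p$, with $p=1$ or $p=i$. By Lemma \ref{Leq} i) we can use \eqref{mom} with $l=4=M^k$. Since $a_k\ne1$,
$$
\int_\C(e^{u^k}+e^{v^k})\zeta^kq=0\qquad\hbox{if }\deg q\le4.
$$
By \eqref{exp1} and \eqref{unif}, the integrand is bounded by $C(1+r)^{-5/2}$ uniformly in $k$. So the identity passes to the limit. Lemma \ref{Lmom} ii) gives $\zeta=0$ for $T_1$ and $T_i$. By Lemma \ref{Leq} ii), $u=v$ is radial about a point.

\smallskip
\emph{Case 2: $\s_1^k\ne\s_2^k$ for all $k$.} We first apply \eqref{mom} to $T_1^k$, with $l=3$ and $q=z^3$. By \eqref{exp1} and \eqref{dip}, $\kappa=-(4-m_1^k)\s_1^k/(4a_k)$. The integral in \eqref{mom} is bounded and $M^k-3\to1$. Therefore $|4-m_1^k|\le C|1-a_k|$. By \eqref{poh} the same bound holds for $|4-m_2^k|$, and hence for $|\s_1^k-\s_2^k|$. Then \eqref{eight} gives
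\begin{equation}\label{quad}
|M^k-4|\le C(1-a_k)^2.
\end{equation}

The angular derivatives of $(u^k,v^k)$ are uniformly bounded and vanish at infinity, so their dipoles are bounded. By Lemma \ref{Ldip} i) and \eqref{dip}, there is a bounded sequence $p_k\in\C$ such that
$$
\xi^k=\big((iz-p_k)\cdot\nabla u^k,\ (iz-p_k)\cdot\nabla v^k\big)
$$
has zero dipole. We may assume that $p_k\to p$. By \eqref{exp2} we have $|\xi^k|\le C(1+r)^{-2}$ and $|\zeta^k|\le C(1+r)^{-4}$, and we can use \eqref{mom} with $l=4$ and bounded $\kappa$. Dividing by $1-a_k$ and using \eqref{quad},
$$
\Big|\int_\C(e^{u^k}+e^{v^k})\zeta^kq\Big|\le C_q|1-a_k|\to0\qquad\hbox{if }\deg q\le4.
$$
Hence the limit $\xi=\big((iz-p)\cdot\nabla u,\ (iz-p)\cdot\nabla v\big)$ has zero dipole and satisfies the assumption of Lemma \ref{Lmom} ii). So $\zeta=0$, and $\xi=0$ by Lemma \ref{Ldip} ii). This means that $u$ and $v$ are radial about $-ip$.
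\end{proof}

\begin{thebibliography}{WZZ}

\bibitem[BGG]{BGG} L. Battaglia, F. Gladiali, M. Grossi, \emph{Nonradial entire solutions for Liouville systems}, J. Differential Equations 263 (2017), 5151--5174.

\bibitem[BM]{BM} H. Brezis, F. Merle, \emph{Uniform estimates and blow-up behavior for solutions of $-\Delta u=V(x)e^u$ in two dimensions}, Comm. Partial Differential Equations 16 (1991), 1223--1253.

\bibitem[CK]{CK} S. Chanillo, M. K.-H. Kiessling, \emph{Conformally invariant systems of nonlinear PDE of Liouville type}, Geom. Funct. Anal. 5 (1995), 924--947.

\bibitem[CL]{CL} W. Chen, C. Li, \emph{Classification of solutions of some nonlinear elliptic equations}, Duke Math. J. 63 (1991), 615--622.

\bibitem[CLZ]{CLZ} Z. Cheng, H. Li, L. Zhang, \emph{Radial symmetry and nondegeneracy for singular Liouville systems with small singular exponents}, arXiv:2611.03456.

\bibitem[CSW]{CSW} M. Chipot, I. Shafrir, G. Wolansky, \emph{On the solutions of Liouville systems}, J. Differential Equations 140 (1997), 59--105.

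\bibitem[GGW]{GGW} F. Gladiali, M. Grossi, J. Wei, \emph{On a general $SU(3)$ Toda system}, Calc. Var. Partial Differential Equations 54 (2015), 3353--3372. Statement numbers refer to arXiv:1407.7217.

\bibitem[JW]{JW} J. Jost, G. Wang, \emph{Classification of solutions of a Toda system in $\R^2$}, Int. Math. Res. Not. (2002), 277--290.

\bibitem[LWY]{LWY} C.-S. Lin, J. Wei, D. Ye, \emph{Classification and nondegeneracy of $SU(n+1)$ Toda system with singular sources}, Invent. Math. 190 (2012), 169--207.

\bibitem[LZ1]{LZ1} C.-S. Lin, L. Zhang, \emph{Profile of bubbling solutions to a Liouville system}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 27 (2010), 117--143.

\bibitem[LZ2]{LZ2} C.-S. Lin, L. Zhang, \emph{On Liouville systems at critical parameters, Part 1: One bubble}, J. Funct. Anal. 264 (2013), 2584--2636.

\bibitem[LZ3]{LZ3} C.-S. Lin, L. Zhang, \emph{Classification of radial solutions to Liouville systems with singularities}, Discrete Contin. Dyn. Syst. 34 (2014), 2617--2637.

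\bibitem[PT]{PT} A. Poliakovsky, G. Tarantello, \emph{On non-topological solutions for planar Liouville systems of Toda-type}, Comm. Math. Phys. 347 (2016), 223--270; arXiv:1508.00149.

\bibitem[WZZ]{WZZ} J. Wei, C. Zhao, F. Zhou, \emph{On nondegeneracy of solutions to $SU(3)$ Toda system}, C. R. Math. Acad. Sci. Paris 349 (2011), 185--190.

\end{thebibliography}

\end{document}
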